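\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{de}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[Volumes of simplices and model sets]{Volumes of simplices and the embedding of Delone sets into model sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Delone set of $\R^d$, $d\geq 3$, has no non-degenerate simplices of arbitrarily small volume if and only if it embeds into a Pisot model set over a number field. For repetitive sets it is enough that the volumes miss an interval. Planar versions are obtained as well.
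\end{abstract}

\maketitle

Which point patterns lie inside a model set, and from which cut-and-project scheme does that model set come? By the theorems of Meyer \cite{Me} and Lagarias \cite{La1}, a Delone set $\Lambda$ embeds into a model set exactly when $\Lambda-\Lambda$ is uniformly discrete, and Aujogue \cite{Auj} constructed the smallest such model set when $\Lambda$ is repetitive. The schemes behind the Penrose, Ammann--Beenker and icosahedral patterns are of a far more special kind: they come from a number field. The usual way to detect this field is to start from a set that already has additive structure, and to ask in addition for an inflation symmetry \cite{Me,La2} or for approximate closure under multiplication \cite{Me,KM}.

We show that none of these assumptions is needed. One condition on volumes forces finite local complexity, the Meyer property and the number field all at once. For a number field $K\subset\R$, let $\PP_K$ be the set of algebraic integers of $K$ whose images under all other embeddings of $K$ have modulus at most $1$. Call a set \emph{arithmetic} if it is contained in an affine image of the model set $\PP_K^{\,d}$ for some $K$.

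\medskip

\noindent\textbf{Theorem.} \textit{Let $\Lambda$ be a Delone set of $\R^d$, and consider the volumes of the non-degenerate $d$-simplices with vertices in $\Lambda$.}

\smallskip

\textit{$(A)$ For $d\geq 3$, these volumes are bounded away from $0$ if and only if $\Lambda$ is arithmetic. For $d=2$, finitely many of them lie in each bounded interval if and only if $\Lambda$ is arithmetic.}

\smallskip

\textit{$(B)$ Suppose that $\Lambda$ is almost repetitive. For $d\geq 3$, either the volumes are dense in $(0,\infty)$ or $\Lambda$ is arithmetic. For $d=2$, they are bounded away from $0$ if and only if $\Lambda$ is arithmetic.}

\medskip

Part $(A)$ is a counterpart for Delone sets of the theorem of Smillie and Weiss \cite{SW} that a translation surface has no small triangles if and only if it is a lattice surface. Part $(B)$ has the form of Margulis' solution of the Oppenheim conjecture \cite{Ma}: a set of values is dense unless there is an arithmetic reason for it not to be. Sargent \cite{Sa} proved a theorem of that form for quadratic forms on model sets, and Bj\"orklund and Fish \cite{BF} studied the volumes spanned by dense subsets of $\Z^d$. In \cite{Ma,Sa,BF} an ambient lattice is given. Here it has to be produced, and the methods are different. The proof passes through a purely incidence-geometric characterization of arithmetic sets (Theorem \ref{main}). Its borrowed tools are Lagarias' address map \cite{La2} and a colouring lemma of Brown \cite{Br}.

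Two examples at the end show that relative density cannot be weakened to positive density, and that the dichotomy of $(B)$ fails in the plane. We do not know whether almost repetitivity can be removed from $(B)$.

\section{Delone sets and arithmetic model sets of $\R^d$}

Throughout, $d\geq 2$, balls are closed, and $B_\rho=B(0,\rho)$. A set $\Lambda\subset\R^d$ is an $(r,R)$-\textbf{Delone set} if distinct points of $\Lambda$ are at distance at least $r$ and every ball of radius $R$ meets $\Lambda$. We always take $R\geq1$. A \textbf{pair} of $\Lambda$ consists of two distinct points of $\Lambda$. It has a length, a line and a direction, and the directions of pairs are the \textbf{directions of} $\Lambda$. A \textbf{plane} is an affine subspace of dimension $2$. The \textbf{tube} of radius $\rho$ about a line is the set of points at distance at most $\rho$ from it.

We use relative density in two ways. First, a segment of length $t$ is followed by a \textbf{chain} of at most $t/R+2$ points of $\Lambda$. These lie within $R$ of the segment, consecutive ones are within $3R$ of each other, and the end points may be prescribed within $R$ of the ends of the segment. Second, affinely independent points $x_0,\dots,x_j\in\Lambda$ can be \textbf{completed} to affinely independent $x_0,\dots,x_d\in\Lambda$ with $|x_i-x_0|\leq 3R$ for $i>j$. Indeed, choose each new point in $B(x_0+2R\nu,R)$, where $\nu$ is a unit vector orthogonal to the affine span of the previous ones.

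The set $\Lambda$ has \textbf{finite local complexity} (FLC) if $\Lambda-\Lambda$ is locally finite, and is a \textbf{Meyer set} if $\Lambda-\Lambda$ is uniformly discrete. It is \textbf{repetitive} if it has FLC and each of its ball-shaped patches recurs along a relatively dense set of translations. We call it \textbf{almost repetitive} if, for every finite $F\subset\Lambda$ and every $\varepsilon>0$, there is a relatively dense set of vectors $t$ such that each point of $F+t$ is within $\varepsilon$ of $\Lambda$. The corresponding points of $\Lambda$ form an $\varepsilon$-\textbf{copy} of $F$. This condition does not presuppose FLC. It holds for repetitive sets, and more generally whenever the hull of $\Lambda$ is minimal in the local rubber topology \cite[Theorem 3.11]{FR}.

The \textbf{volume spectrum} of $\Lambda$ is
\[
\Vol(\Lambda):=\big\{\,|\det(x_1-x_0,\dots,x_d-x_0)| \;:\; x_0,\dots,x_d\in\Lambda\,\big\}.
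\]
We say that $\Lambda$ has \textbf{no small simplices} if $\Vol(\Lambda)\cap(0,c)=\emptyset$ for some $c>0$.

Let $K\subset\R$ be a number field with ring of integers $\mathcal O_K$. For $C\geq 1$ put
\[
\PP_K(C):=\{a\in\mathcal O_K : |\sigma(a)|\leq C \text{ for every embedding }\sigma:K\to\mathbb C,\ \sigma\neq\mathrm{id}\},
\]
and $\PP_K:=\PP_K(1)$. The set $\PP_K^{\,d}$ is a model set. Its lattice is the Minkowski embedding of $\mathcal O_K^d$, and its window is a product of intervals and discs (see \cite{Me,Pl}). For $K=\Q$ it is $\Z^d$.

\begin{de}
A subset of $\R^d$ is \textbf{arithmetic} if it is contained in $g(\PP_K^{\,d})$ for some number field $K\subset\R$ and some invertible affine map $g$.
\end{de}

Each $\PP_K(C)$ is uniformly discrete, because a non-zero algebraic integer has norm of modulus at least $1$. By Minkowski's theorem there is a non-zero $\theta\in\mathcal O_K$ with $\theta\,\PP_K(C)\subseteq\PP_K$, so the choice $C=1$ in the definition is immaterial. Arithmetic Delone sets are Meyer sets.

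\begin{lem}\label{easy}
Let $\Lambda\subseteq g(\PP_K^{\,d})$, and let $A$ be the linear part of $g$.

$(i)$ The set $\Vol(\Lambda)$ is uniformly discrete.

$(ii)$ If $\Lambda$ is a Delone set and $u\in AK^d$ is non-zero, then $\Lambda$ has two pairs of direction $u$ on distinct lines.
\end{lem}

\begin{proof}
We may take $g=\mathrm{id}$. All determinants then lie in $\PP_K(2^dd!)$, which gives $(i)$. For $(ii)$, assume $u\in\mathcal O_K^d$ and $u_1\neq0$. The map $x\mapsto(u_1x_i-u_ix_1)_{i\geq2}$ has kernel $\R u$ and sends $\Lambda$ into some $\PP_K(C)^{d-1}$. So the infinitely many points of $\Lambda$ in a tube of radius $R$ and direction $u$ lie on finitely many lines of direction $u$, and one of these lines contains a pair. Apply this to two disjoint tubes.
\end{proof}

\section{A general criterion}

This section is where the number field appears. We show that the address map of \cite{La2} is linear up to a bounded error, and then read off the field from its linear part.

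\begin{prop}\label{core}
Let $\Lambda$ be an $(r,R)$-Delone set with FLC. Suppose that for each direction $u$ of $\Lambda$ there is $n_u$ such that, in every tube of radius $R$ and direction $u$, the points of $\Lambda$ lie on at most $n_u$ lines of direction $u$. Then $\Lambda$ is arithmetic.
\end{prop}

\begin{proof}
Assume $0\in\Lambda$. Choose $d$ independent directions of $\Lambda$ as coordinate axes, and then a point $u_0\in\Lambda$ with no vanishing coordinate. Scale the basis vectors $e_1,\dots,e_d$ so that $u_0=e_1+\dots+e_d$. All coordinates below refer to this basis.

By FLC there are finitely many possible steps in a chain, so the group $M$ generated by $\Lambda$ is finitely generated. Fix a norm on the finite-dimensional real vector space $W:=M\otimes_\Z\R$. Define $\varphi:\R^d\to W$ by $\varphi(x)=y\otimes1$, where $y$ is a point of $\Lambda$ nearest to $x$. This map is bounded on bounded sets. For a direction $u$ of $\Lambda$, let $W_u\subseteq W$ be the real span of $(M\cap\R u)\otimes 1$. Linearly independent directions give independent subspaces of $W$.

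\smallskip

\emph{The map $\varphi$ is almost linear.} We claim that, uniformly in $x\in\R^d$ and $t\in\R$,
\begin{equation}\label{along}
\varphi(x+tu)-\varphi(x)\in W_u+O_u(1).
\end{equation}
Indeed, a chain following the segment $[x,x+tu]$ lies on at most $n_u$ lines of direction $u$. From its first point, jump to the last point of the chain on the same line, take one step, and repeat. The jumps contribute elements of $W_u$, and fewer than $n_u$ steps are taken. This proves \eqref{along}.

Write $W=W_{e_1}\oplus\dots\oplus W_{e_d}\oplus W'$, and let $\alpha_i(t)$ be the $W_{e_i}$-component of $\varphi(te_i)$. By \eqref{along}, a move parallel to $e_j$ changes every component of $\varphi$ other than the $W_{e_j}$-component by $O(1)$. Hence
\[
\varphi(x)=\alpha_1(x_1)+\dots+\alpha_d(x_d)+O(1).
\]
Apply \eqref{along} with $u=u_0$ at $x=t'e_j$ and at $x=0$, and subtract. We get
\[
\alpha_j(t'+t)-\alpha_j(t')-\alpha_j(t)\in W_{u_0}+O(1).
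\]
The left side lies in $W_{e_j}$, and $W_{e_j}\cap W_{u_0}=0$. So it is bounded. Therefore $t\mapsto\lim_n2^{-n}\alpha_j(2^nt)$ is additive and at bounded distance from $\alpha_j$. Being locally bounded, it is linear. We obtain a linear map $s:\R^d\to W$ with
\begin{equation}\label{linear}
\varphi=s+O(1),\qquad s(u)\in W_u\ \text{ for every direction $u$ of $\Lambda$},
\end{equation}
the second property coming from \eqref{along} as $t\to\infty$. The map $s$ is injective, because the linear map $y\otimes t\mapsto ty$ sends $\varphi(x)$ to $x+O(1)$.

\smallskip

\emph{The field.} View $W$ inside $\R^d\otimes_\Q\R=(\R\otimes_\Q\R)^d$, with real scalars acting on the right-hand factor. The vector $s(e_i)\in W_{e_i}$ has a single non-zero entry $\lambda_i\in\R\otimes_\Q\R$, in position $i$. If $u=(a_1,\dots,a_d)$ is a direction of $\Lambda$, every element of $W_u$ has the form $((a_i\otimes1)z)_i$ with $z\in\R\otimes_\Q\R$. So \eqref{linear} provides $z$ with
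\[
(1\otimes a_i)\lambda_i=(a_i\otimes1)z\qquad(1\leq i\leq d).
\]
Taking $u=u_0$ shows that all the $\lambda_i$ equal one element $\lambda\neq0$. For a general direction, scale $u$ so that one coordinate is $1$. Then $z=\lambda$, and all coordinates of $u$ belong to
\[
K:=\{a\in\R:(a\otimes1)\lambda=(1\otimes a)\lambda\}.
\]
This set is a subfield of $\R$. Let $S$ be the smallest $\Q$-subspace of $\R$ with $\lambda\in S\otimes\R$. It is non-zero and finite-dimensional. For $a\in K\setminus\{0\}$, the corresponding subspaces for $(a\otimes1)\lambda$ and $(1\otimes a)\lambda$ are $aS$ and $S$. Thus $S$ is a vector space over $K$, and $K$ is a number field.

A point of $\Lambda$ outside $\R u_0$ is the intersection of a line through $0$ and a line through $u_0$, both with directions in $K^d$. So it lies in $K^d$. A point of $\Lambda$ on $\R u_0$ is the intersection of $\R u_0$ with a line through a point of the first kind, so it lies in $K^d$ as well. Hence $M\subset K^d$ and $\lambda\in K\otimes\R$.

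\smallskip

\emph{The window.} Let $\sigma\neq\mathrm{id}$ be an embedding of $K$, extended to $K\otimes\R$ by $a\otimes t\mapsto\sigma(a)t$. The definition of $K$ gives $(\sigma(a)-a)\sigma(\lambda)=0$ for all $a\in K$, so $\sigma(\lambda)=0$. Thus $\sigma$, applied to each coordinate, vanishes on $s(\R^d)$. By \eqref{linear} it is bounded on $\Lambda$. Choosing an integer $q\geq1$ with $qM\subseteq\mathcal O_K^d$, we find $q\Lambda\subseteq\PP_K(C)^d$ for some $C$.
\end{proof}

\section{Statement and proof of the theorem}

The link between volumes and Proposition \ref{core} is the following condition.

\begin{de}\label{pencil}
A Delone set has the \textbf{pencil property} if there is a function $N$ such that, for every $k$ and every pair of length at most $k$, with line $L$, the points of the set in the tube of radius $k$ about $L$ are covered by
\begin{itemize}
\item $N(k)$ planes containing $L$, if $d\geq3$;
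\item $N(k)$ lines parallel to $L$, if $d=2$.
\end{itemize}
\end{de}

\begin{theo}\label{main}
For a Delone set $\Lambda$ of $\R^d$, $d\geq2$, consider the conditions:

$(i)$ $\Lambda$ is arithmetic;

$(ii)$ $\Vol(\Lambda)$ is locally finite;

$(iii)$ $\Lambda$ has the pencil property;

$(iv)$ $\Lambda$ has no small simplices;

$(v)$ $\Vol(\Lambda)$ is not dense in $[0,\infty)$.

\noindent Conditions $(i)$--$(iii)$ are equivalent, and for $d\geq3$ so are $(i)$--$(iv)$. If $\Lambda$ is almost repetitive, then $(i)$--$(iv)$ are equivalent for $d=2$, and $(i)$--$(v)$ are equivalent for $d\geq3$.
\end{theo}

Lemma \ref{easy} gives $(i)\Rightarrow(ii)$, and $(ii)\Rightarrow(iv)\Rightarrow(v)$ are clear. Step 1 derives the pencil property from the hypotheses on volumes, and Steps 2 to 5 prove $(iii)\Rightarrow(i)$. The almost repetitive case is completed in Section \ref{last}.

\medskip

\textbf{Step 1: From volumes to pencils.} Let $x,x+u$ be a pair of length at most $k$, with line $L$. If $d=2$ and $y$ is within $k$ of $L$, then $|\det(u,y-x)|\leq k^2$. Under $(ii)$ this determinant takes a number of values bounded in terms of $k$. Each value corresponds to one line parallel to $L$, so $(iii)$ holds.

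Now let $d\geq3$ and $\Vol(\Lambda)\cap(0,c)=\emptyset$. Let $y,y'\in\Lambda$ be within $k$ of $L$ and span with $L$ two distinct planes, at angle $\beta$. Completing $x,x+u,y,y'$ to a simplex gives
\[
c\leq|u\wedge(y-x)\wedge(y'-x)|\,(3R)^{d-3}\leq k^3(3R)^{d-3}\sin\beta .
\]
So these planes are separated by an angle depending only on $k$, and their number is bounded. Hence $(iv)\Rightarrow(iii)$.

\medskip

From now on we fix $r$, $R$ and $N$. We write $\CC$ for the class of all $(r,R)$-Delone sets having the pencil property with function $N$. All constants may depend on $d,r,R,N$, but never on the member of $\CC$.

\medskip

\textbf{Step 2: Local rigidity.} We first show that the lines of short pairs cannot cross at a small angle.

\begin{lem}\label{cross}
For each $k$ there is $\beta(k)>0$ with the following property. If two pairs of $\Gamma\in\CC$ have length at most $k$ and their lines meet in exactly one point, then the angle between these lines is at least $\beta(k)$. Consequently, in any plane, the pairs of length at most $k$ have at most $\pi/\beta(k)$ directions.
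\end{lem}

\begin{proof}
Let the lines $L,L'$ meet at $p$ with angle $\beta$. Let $e$ be a unit vector along $L$, and put $n=N(\max(k,4R))$.

Let $d=2$. Choose $z_m\in\Gamma\cap B(p+3mRe,R)$ for $0\leq m\leq n^2$. If $\beta$ is small in terms of $n$, these $n^2+1$ distinct points are within $4R$ of both lines. But $n$ parallels to $L$ and $n$ parallels to $L'$ have only $n^2$ intersection points.

Let $d\geq3$, and let $\nu$ be a unit vector orthogonal to the plane $\Pi$ spanned by $L$ and $L'$. Choose
\[
z_m\in\Gamma\cap B(p+8^mRe+2R\nu,\,R),\qquad1\leq m\leq n^2+1 .
\]
If $\beta$ is small in terms of $n$, these points are within $4R$ of both lines. As $z_m\notin\Pi$, the planes spanned by $(L,z_m)$ and by $(L',z_m)$ are distinct, and they meet in the line through $p$ and $z_m$. There are at most $n^2$ such couples of planes. Hence $z_{m'}-p=\kappa(z_m-p)$ for some $m<m'$ and some real $\kappa$. The $\nu$-components lie in $[R,3R]$, so $0<\kappa\leq3$. The $e$-components then give $8^{m+1}-1\leq3(8^m+1)$, which is false.
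\end{proof}

Next we show that a large patch determines the possible positions of all other points.

\begin{lem}\label{extend}
There is $\rho_0\geq3R$ such that the following holds for all $\Gamma\in\CC$ and $\rho\geq\rho_0$. Every $z\in\Gamma$ with $\rho<|z|\leq\rho+1$ is the only common point of
\begin{itemize}
\item some planes spanned by triples of $\Gamma\cap B_\rho$, if $d\geq3$;
\item two lines, each passing through a point of $\Gamma\cap B_\rho$ and parallel to a pair of $\Gamma\cap B_\rho$, if $d=2$.
\end{itemize}
\end{lem}

\begin{proof}
Put $n=N(104R)$, $s_m=100R\cdot8^m$ and $\rho_0=2s_{n+1}$. Let $e=-z/|z|$. The ball $B(z+100Re,4R)$ contains two points of $\Gamma$ not collinear with $z$. Indeed, take the first in $B(z+100Re,R)$, and the second within $3R$ of the first and off the line joining it to $z$.

Let $z'$ be either of them. Let $L$ be the line through $z$ and $z'$, and put $f=(z'-z)/|z'-z|$. Then $96R\leq|z'-z|\leq104R$ and $\langle e,f\rangle\geq0.95$. For $96R\leq s\leq|z|/2$ we have $|z+sf|^2\leq|z|^2-s|z|$, so $|z+sf|\leq|z|-s/2$. Therefore $B(z+sf,3R)\subseteq B_\rho$. In particular $z'\in B_\rho$.

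Given a unit vector $\nu\perp f$, choose $y_m\in\Gamma\cap B(z+s_mf+2R\nu,R)$ for $1\leq m\leq n+1$. These points lie in $B_\rho$, at distances from $L$ between $R$ and $3R$.

If $d=2$, two of them lie on a parallel to $L$. So $L$ is a line of the required kind.

If $d\geq3$, two of them, $y_m$ and $y_{m'}$ with $m<m'$, lie in a plane $\Pi\supset L$. They are not collinear with $z'$. Otherwise $y_{m'}-z'=\kappa(y_m-z')$, with $|\kappa|\leq3$ by the distances to $L$, and the $f$-components would give the false inequality $8s_m-105R\leq3s_m$. So $\Pi$ is spanned by a triple of $\Gamma\cap B_\rho$. Repeating the construction with $\nu\perp\Pi$ gives a second such plane $\Pi'\neq\Pi$ containing $L$, and $L=\Pi\cap\Pi'$.

The two choices of $z'$ give two lines meeting only at $z$.
\end{proof}

We call $P_x=P_x(\Gamma):=(\Gamma-x)\cap B_{\rho_0}$ the \textbf{patch} of $\Gamma$ at $x\in\Gamma$. A \textbf{form} of $\R^d$ is the span of a basis of $\R^d$ over some subfield of $\R$. A patch $P$ contains a basis, so there is a smallest form $V(P)$ containing $P$. It is the span of this basis over the field generated by the coordinates of the points of $P$.

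\begin{cor}\label{branch}
$(i)$ For $\Gamma\in\CC$ and $x\in\Gamma$ one has $\Gamma-x\subset V(P_x)$.

$(ii)$ Given a patch $P$ and a radius $\rho$, there are finitely many sets $(\Gamma-x)\cap B_\rho$ with $\Gamma\in\CC$ and $P_x(\Gamma)=P$.

$(iii)$ Let $\Gamma_n\in\CC$ contain $0$, and suppose that the patches $P_0(\Gamma_n)$ range over a finite set. Then there are $\Gamma\in\CC$ and a subsequence which, on each ball, eventually coincides with $\Gamma$.
\end{cor}

\begin{proof}
Parts $(i)$ and $(ii)$ follow from Lemma \ref{extend} by induction on the radius. For $(i)$, note that if affine subspaces defined over a field meet in a single point, then this point is defined over the same field. Part $(iii)$ follows from $(ii)$ by a diagonal argument, since membership in $\CC$ can be tested on bounded regions.
\end{proof}

In particular, a member of $\CC$ with finitely many patches has FLC.

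\medskip

\textbf{Step 3: Finite complexity along tubes.} We say that a direction $u$ is $k$-\textbf{good} at $x\in\Gamma$ if $\Gamma\cap B(x,k)$ contains two pairs of direction $u$ on distinct lines.

\begin{lem}\label{tube}
Let $\Gamma\in\CC$, let $u$ be $k$-good at $x\in\Gamma$, and let $T$ be the tube of radius $\rho$ about $x+\R u$.

$(i)$ The set $\Gamma\cap T$ lies on a number of lines of direction $u$ that is bounded in terms of $k$ and $\rho$.

$(ii)$ The patches at the points of $\Gamma\cap T$ belong to a finite set that depends only on $P_x$, $k$ and $\rho$.
\end{lem}

\begin{proof}
Here ``bounded'' means bounded in terms of $k$ and $\rho$, and we take $|u|=1$.

$(i)$ For $d=2$ this is the pencil property. Let $d\geq3$. Let $L_1,L_2$ be the lines of the two pairs, and $\Pi$ the plane they span. For $y\notin\Pi$, the planes spanned by $(L_1,y)$ and $(L_2,y)$ meet in $y+\R u$. So in any tube of bounded radius about $L_1$, the points of $\Gamma$ off $\Pi$ lie on boundedly many lines of direction $u$.

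Take $x_1\in L_1\cap B(x,k)$ and a unit vector $\nu\perp\Pi$. Choose a point of $\Gamma$ in each ball $B(x_1+3mRu+2R\nu,R)$, $m=0,1,\dots$. These points are off $\Pi$, so among boundedly many of them two lie on a line $L_3$ of direction $u$. They form a pair of bounded length. The plane spanned by $L_1$ and $L_3$ meets $\Pi$ only in $L_1$. So the argument above, applied to $L_1$ and $L_3$, covers the points of $\Gamma\cap T$ in $\Pi\setminus L_1$.

$(ii)$ By $(i)$, the points of $\Gamma$ in the tube of radius $\rho+\rho_0+4R$ lie on boundedly many lines of direction $u$. Consider a pair of length at most $\rho_0+3R$ whose points lie on two distinct lines of this family. Its difference vector is determined by the two lines and by its direction. The two lines are coplanar, so Lemma \ref{cross} leaves boundedly many possibilities.

Now let $y\in\Gamma$ lie in the tube $T'$ of radius $\rho+R$, and let $y'\in\Gamma$ satisfy $|y'-y|\leq\rho_0$. If $y'\notin y+\R u$, then $y'-y$ is one of the vectors just counted. Otherwise it is a sum of two of them, as one sees by passing through a point of $\Gamma$ within $3R$ of $y$ and off $y+\R u$. Thus the number $n$ of patches at the points of $\Gamma\cap T'$ is bounded.

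Draw an arrow $P\to P'$ when some member of $\CC$ has two points within $3R$ of each other with patches $P$ and $P'$. By Corollary \ref{branch}$(ii)$, finitely many arrows leave each patch. Any $y\in\Gamma\cap T$ is joined to $x$ by a chain in $T'$. This gives a walk from $P_x$ to $P_y$ visiting at most $n$ different patches. After erasing loops, it has fewer than $n$ arrows. Only finitely many patches can be reached from $P_x$ in this way.
\end{proof}

\begin{lem}\label{onegood}
Every $\Gamma\in\CC$ has a direction that is $k$-good at some point, for some $k$.
\end{lem}

\begin{proof}
Let $L=x+\R e$, with $|e|=1$, be the line of a pair, and let $\nu\perp e$ be a unit vector. Choose $y_m\in\Gamma\cap B(x+3mRe+2R\nu,R)$ for $m\geq0$. These points are distinct and off $L$. If $d=2$, two of them lie on a parallel to $L$, and we are done.

If $d\geq3$, they lie on a finite number $n$ of planes containing $L$. Among any $n+1$ consecutive ones, two are in the same plane. Hence one plane contains infinitely many pairs $y_m,y_{m'}$ of uniformly bounded length. By Lemma \ref{cross}, infinitely many of these pairs have the same direction. If they are not all on one line, we are done. If they are, this line contains infinitely many $y_m$, so it is parallel to $L$ and distinct from it.
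\end{proof}

\medskip

\textbf{Step 4: An arithmetic set in the hull.} We say that a Delone set $\Gamma'$ \textbf{occurs in} $\Gamma$ if, for all $x'\in\Gamma'$ and all $\rho$, there is $x\in\Gamma$ with $(\Gamma'-x')\cap B_\rho=(\Gamma-x)\cap B_\rho$. If $\Gamma\in\CC$, this forces $\Gamma'\in\CC$.

\begin{prop}\label{hull}
Some arithmetic Delone set occurs in every $\Gamma\in\CC$.
\end{prop}

\begin{proof}
A \emph{disc} parallel to a linear subspace $E$ is a set $p+(E\cap B_D)$, and $D$ is its radius. We prove the following statement by induction on $j=1,\dots,d$.

\smallskip

$(*_j)$ \emph{There are a subspace $E$ of dimension $j$, a finite set $\FF$ of patches, and discs parallel to $E$ of arbitrarily large radius, such that all points of $\Gamma$ within $R$ of these discs have their patch in $\FF$.}

\smallskip

Lemmas \ref{onegood} and \ref{tube} give $(*_1)$. Assume $(*_j)$ with $j<d$. Colour each point of each disc by the patch at a nearest point of $\Gamma$. Brown's lemma (Lemma \ref{brown} below) provides a patch $P$, a constant $G$ and arbitrarily large discs $\Delta$ parallel to $E$ with this property: every $q\in\Delta$ is within $G$ of a point $x_q\in\Gamma$ with patch $P$.

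Choose $u\in P\setminus E$. Fix $h$ so large that vectors of $E$ of length $h$ are at distance more than $2G$ from $\R u$, and keep only discs of radius at least $h$. Given $q\in\Delta$, take $q'\in\Delta$ with $|q'-q|=h$. The pairs $x_q,x_q+u$ and $x_{q'},x_{q'}+u$ lie on distinct lines. So $u$ is $k$-good at $x_q$, with $k=h+2G+\rho_0$.

The tubes of radius $G+R$ about the lines $x_q+\R u$ contain all points within $R$ of $\Delta+\R u$. By Lemma \ref{tube}$(ii)$, the patches in these tubes belong to one finite set, independent of $q$ and $\Delta$. The sets $\Delta+\R u$ contain arbitrarily large discs parallel to $E\oplus\R u$, so $(*_{j+1})$ holds.

By $(*_d)$ and Corollary \ref{branch}$(iii)$, a set with finitely many patches occurs in $\Gamma$. It has FLC, so a minimal subsystem of its hull provides a repetitive set $\Gamma'$ that also occurs in $\Gamma$. Each pair of $\Gamma'$ has a relatively dense set of translates in $\Gamma'$. Hence each direction of $\Gamma'$ is $k$-good at all points, for some $k$ depending on the direction. By Lemma \ref{tube}$(i)$, Proposition \ref{core} applies to $\Gamma'$.
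\end{proof}

\begin{cor}\label{allgood}
Let $P$ be a patch and let $u\in V(P)$ be non-zero. There is $k=k(P,u)$ such that $u$ is $k$-good at $x$ whenever $\Gamma\in\CC$ and $P_x(\Gamma)=P$.
\end{cor}

\begin{proof}
Let $P_x(\Gamma)=P$, and let $\Gamma'\subseteq g(\PP_K^{\,d})$ occur in $\Gamma$. The form $V'=AK^d$, where $A$ is the linear part of $g$, contains $\Gamma'-\Gamma'$. Some $y\in\Gamma$ has the same patch as a point of $\Gamma'$. So $\Gamma-y\subset V(P_y)\subseteq V'$ by Corollary \ref{branch}$(i)$. It follows that $P\subset V'$, and hence $u\in V'$. By Lemma \ref{easy}$(ii)$, $\Gamma'$ has two pairs of direction $u$ on distinct lines, and therefore so does $\Gamma$. Thus $u$ is $k$-good at $x$ for some $k$.

If no single $k$ served for all $(\Gamma,x)$, Corollary \ref{branch}$(iii)$ would give a member of $\CC$ with patch $P$ at $0$ in which $u$ is $k$-good at $0$ for no $k$. We have just excluded this.
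\end{proof}

\medskip

\textbf{Step 5: Concluding argument.} Let $\Lambda\in\CC$. By Corollary \ref{branch}$(i)$, we have $\Lambda-\Lambda\subset V(P_x)$ for every $x\in\Lambda$. So Corollary \ref{allgood} applies to every direction of $\Lambda$ at every point.

Choose a basis $e_1,\dots,e_d$ of $\R^d$ in $\Lambda-\Lambda$, and let $E_j$ be the span of $e_1,\dots,e_j$. We claim that the points of $\Lambda$ within $R$ of $E_j$ have finitely many patches. This is clear for $E_0=\{0\}$. If it holds for some $j<d$, then $e_{j+1}$ is $k$-good at all these points $x$, with a single $k$. The tubes of radius $2R$ about the lines $x+\R e_{j+1}$ contain every point within $R$ of $E_{j+1}$. So Lemma \ref{tube}$(ii)$ gives the claim for $j+1$.

For $j=d$ we find that $\Lambda$ has finitely many patches, and hence FLC. By Corollary \ref{allgood} again, each direction of $\Lambda$ is $k$-good at all points, for some $k$ depending on the direction. Lemma \ref{tube}$(i)$ and Proposition \ref{core} now show that $\Lambda$ is arithmetic. This proves $(iii)\Rightarrow(i)$. \hfill$\square$

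\section{On colourings and almost repetitive sets}\label{last}

We begin with the colouring lemma used in Step 4. It is a finite version of Brown's lemma \cite{Br}, and we include the short proof.

\begin{lem}\label{brown}
Let $\Delta_n$ be balls in a Euclidean space with radii tending to infinity, each coloured with a fixed finite set of colours. Then there are a colour, a constant $G$ and arbitrarily large balls, each inside some $\Delta_n$, in which every point is within $G$ of a point of $\Delta_n$ of that colour.
\end{lem}

\begin{proof}
We use induction on the number of colours, the case of one colour being clear. Suppose that the first colour does not work. Then for each $G$ there is $D$ such that every ball of radius $D$ inside a $\Delta_n$ contains a point at distance more than $G$ from that colour. Apply this to the ball concentric with a $\Delta_n$ of radius at least $D+G$. We obtain a ball of radius $G$ inside $\Delta_n$ that avoids the first colour. The induction hypothesis applies to these balls as $G\to\infty$.
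\end{proof}

It remains to deduce the pencil property from a gap in the volume spectrum. Such a gap creates infinite empty slabs, and we show that slabs of nearly equal directions can be stacked into a large hole.

\begin{prop}\label{corridor}
Let $\Lambda$ be an almost repetitive Delone set with $\Vol(\Lambda)\cap(a,b)=\emptyset$, where $0\leq a<b$. For each $k$, the hyperplanes spanned by points $x_0,\dots,x_{d-1}\in\Lambda$ with
\[
0<|(x_1-x_0)\wedge\dots\wedge(x_{d-1}-x_0)|\leq k
\]
have finitely many directions.
\end{prop}

\begin{proof}
For such points, write $\det(x_1-x_0,\dots,x_{d-1}-x_0,y-x_0)=\langle n,y-x_0\rangle$, so that $0<|n|\leq k$. The open slab $\{y: a<\langle n,y-x_0\rangle<b\}$ misses $\Lambda$. For small $\varepsilon$, each $\varepsilon$-copy of these points gives in the same way an empty slab of width at least $w:=(b-a)/2k$. Its normal is as close to $n$ as we wish, and its distance to the copy is bounded.

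Suppose that there are infinitely many directions. Their unit normals then accumulate at some unit vector $\nu$. By almost repetitivity we obtain the following.

\smallskip

$(\dagger)$ \emph{For each $\beta>0$ there are $\beta_0\in(0,\beta)$ and $T$ such that every point of $\R^d$ is within $T$ of the median hyperplane of an empty slab of width at least $w$, whose normal makes with $\nu$ an angle in $[\beta_0,\beta]$.}

\smallskip

Put $h_m=mw/4$. We show by induction on $m$ that, for every $D$, some cylinder
\[
Z(p,D,h_m):=\{p+y+t\nu \,:\, y\perp\nu,\ |y|\leq D,\ 0\leq t<h_m\}
\]
misses $\Lambda$. For $m=0$ the cylinder is the empty set.

Given $D$, choose $\beta\leq\pi/3$ with $D\tan\beta\leq w/8$, and take $\beta_0$ and $T$ from $(\dagger)$. Put $D_0=(2T+h_m+w)/\tan\beta_0$. By induction, some $Z(p,D+D_0,h_m)$ misses $\Lambda$. Apply $(\dagger)$ at $p$. In the coordinates $(y,t)$, the median hyperplane of the slab is a graph $t=t_0+\langle v,y\rangle$, with $|t_0|\leq2T$ and $\tan\beta_0\leq|v|\leq\tan\beta$. So it has height $h_m+w/8$ above some $y_0$ with $|y_0|\leq D_0$. Above the ball $|y-y_0|\leq D$, its height stays in $[h_m,h_{m+1}]$. Above this ball the slab therefore contains all points with $h_m\leq t\leq h_{m+1}$. Hence $Z(p+y_0,D,h_{m+1})$ misses $\Lambda$.

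Taking $h_m>2R$ and $D>R$ contradicts relative density.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $\Lambda$ be almost repetitive.

\smallskip

\emph{The case $d\geq3$: $(v)\Rightarrow(iii)$.} Let $x_0,x_1$ be a pair of length at most $k$, and let $x_2\in\Lambda$ be off its line and within $k$ of it. Then $|(x_1-x_0)\wedge(x_2-x_0)|\leq k^2$. Complete these three points to a simplex. Their plane is the intersection of the hyperplanes of the $d-2$ facets that contain all three. Proposition \ref{corridor} applies to these facets with the bound $k^2(3R)^{d-3}$. So the direction of the plane belongs to a finite set depending only on $k$, which gives $(iii)$.

\smallskip

\emph{The case $d=2$: $(iv)\Rightarrow(iii)$.} Let $\Vol(\Lambda)\cap(0,c)=\emptyset$. By Proposition \ref{corridor}, the pairs of length at most $k$ have finitely many directions, for every $k$. It is therefore enough to prove that, for each pair $x,x+u$, the heights of the points of $\Lambda$ above $\R u$ form a uniformly discrete set.

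For small $\varepsilon$, the $\varepsilon$-copies of this pair have length at most $2|u|$. By the finiteness of directions, they are exactly parallel to $u$. The line of such a copy is at distance at least $c/2|u|$ from all points of $\Lambda$ off it. So each tube about $\R u$ contains only finitely many of these lines. The copies are relatively dense, so we may colour each point of $\R u$ by the line of a nearest copy, using finitely many colours. Lemma \ref{brown} gives a line $L$ parallel to $u$, a constant $G$, and arbitrarily long intervals of $L$ in which every point is within $G$ of $\Lambda\cap L$.

Let $y,z\in\Lambda$ have heights differing by $\eta>0$. There is an $\eta/4$-copy $y',z'$ of $y,z$ within a fixed distance of the midpoint of any of these intervals. The heights of $y'$ and $z'$ differ by some $\eta'\in[\eta/2,3\eta/2]$. So the line through $y'$ and $z'$ meets $L$ at a point $p$ whose distance to the midpoint is bounded independently of the interval. If the interval is long enough, there is $x'\in\Lambda\cap L$ with $0<|x'-p|\leq3G$. Then
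\[
c\leq|\det(y'-x',z'-x')|=|x'-p|\,\eta'\leq\tfrac92G\eta ,
\]
and $\eta\geq2c/9G$.
\end{proof}

Thus, for $d\geq3$, every almost repetitive Delone set that is not a Meyer set has a dense volume spectrum. The same holds for every repetitive Meyer set that is not arithmetic. We also obtain a description of the optimal embedding of \cite{Auj}. The main theorem of that paper attaches to a repetitive Meyer set $\Lambda$ a model set $\underline\Lambda\supseteq\Lambda$ that is contained in every model set containing $\Lambda$.

\begin{cor}
Let $\Lambda\ni0$ be a repetitive Delone set of $\R^d$, $d\geq2$, with no small simplices. Then $\Lambda$ is a Meyer set, and its smallest model set $\underline\Lambda$ is arithmetic. In particular $\underline\Lambda$ has no small simplices either.
\end{cor}

\begin{proof}
By Theorem \ref{main}, $\Lambda$ is arithmetic. As $0\in\Lambda$, it lies in a linear image of $\PP_K(2)^d$ for some $K$. This image is a model set, so it contains $\underline\Lambda$.
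\end{proof}

We end with the two examples announced at the beginning.

\begin{ex}[Positive density is not enough]
Let $\alpha\in\R^d$ have irrational coordinates. For $m\in\Z^d$, let $n(m)\in[1,2)$ be $1$ plus the fractional part of $\langle\alpha,m\rangle$, and put
\[
\Lambda=\{m/n(m): m\in\Z^d\text{ primitive or zero}\}.
\]
This set is locally finite, and $\Lambda\cap B_T$ has at least a constant times $T^d$ points for large $T$. The determinant of $d+1$ rows $(n(m_i),m_i)$ is an integer, so the non-zero elements of $\Vol(\Lambda)$ are at least $2^{-d-1}$. On the other hand, the simplices given by $m=0,\ e_1+je_2,\ e_2,\dots,e_d$, for $j\in\Z$, have infinitely many different determinants in $[2^{-d},1]$. By Lemma \ref{easy}, $\Lambda$ is not arithmetic.
\end{ex}

\begin{ex}[Condition $(v)$ is not enough in the plane]
We use a scheme with an integral symplectic form, of the kind appearing in \cite{RSW}. Compare also \cite[Example 2.4]{Sa}. Let $\tau$ be a transcendental real number. For $m,n\in\Z^2$ put
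\[
x=\frac{m+\tau n}{\sqrt{1+\tau^2}},\qquad x^*=\frac{n-\tau m}{\sqrt{1+\tau^2}} .
\]
Let $\Lambda$ consist of the points $x$ with $x^*$ in a generically placed disc of radius $1/4$. This is a repetitive model set. Since
\[
\det(x,x')+\det(x^*,x'^*)=\det(m,m')+\det(n,n')\in\Z,
\]
we have $\Vol(\Lambda)\subset\Z+[-1/4,1/4]$. The internal space is connected, so $\Lambda-\Lambda$ generates the whole group of points $x$. This group contains two parallel vectors with ratio $\tau$. For an arithmetic set such a ratio would be algebraic, so $\Lambda$ is not arithmetic.
\end{ex}

\begin{thebibliography}{99}

\bibitem{Auj} J.-B. Aujogue, \emph{Optimal embedding of Meyer sets into model sets}, arXiv preprint, November 2014.

\bibitem{BF} M. Bj\"orklund and A. Fish, \emph{Simplices in large sets and directional expansion in ergodic actions}, Forum Math. Sigma 12 (2024).

\bibitem{Br} T. C. Brown, \emph{An interesting combinatorial method in the theory of locally finite semigroups}, Pacific J. Math. 36 (1971), 285--289.

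\bibitem{FR} D. Frettl\"oh and C. Richard, \emph{Dynamical properties of almost repetitive Delone sets}, Discrete Contin. Dyn. Syst. 34 (2014), 531--556.

\bibitem{KM} K. Krupi\'nski and S. Machado, \emph{On the structure of approximate rings}, arXiv:2604.04581.

\bibitem{La1} J. C. Lagarias, \emph{Meyer's concept of quasicrystal and quasiregular sets}, Comm. Math. Phys. 179 (1996), 365--376.

\bibitem{La2} J. C. Lagarias, \emph{Geometric models for quasicrystals I. Delone sets of finite type}, Discrete Comput. Geom. 21 (1999), 161--191.

\bibitem{Ma} G. A. Margulis, \emph{Formes quadratiques ind\'efinies et flots unipotents sur les espaces homog\`enes}, C. R. Acad. Sci. Paris S\'er. I 304 (1987), 249--253.

\bibitem{Me} Y. Meyer, \emph{Algebraic Numbers and Harmonic Analysis}, North-Holland, 1972.

\bibitem{Pl} P. A. B. Pleasants, \emph{Designer quasicrystals: cut-and-project sets with pre-assigned properties}, in Directions in Mathematical Quasicrystals, CRM Monogr. Ser. 13, AMS, 2000.

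\bibitem{RSW} R. R\"uhr, Y. Smilansky and B. Weiss, \emph{Classification and statistics of cut-and-project sets}, J. Eur. Math. Soc. 26 (2024).

\bibitem{Sa} O. G. Sargent, \emph{Values of quadratic forms on quasicrystals and a related problem}, arXiv:1711.00411.

\bibitem{SW} J. Smillie and B. Weiss, \emph{Characterizations of lattice surfaces}, Invent. Math. 180 (2010), 535--557.

\end{thebibliography}

\end{document}
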